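# An $n^n$ theorem for Kleinian singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a Kleinian singularity of type $A$, $D$ or $E$. We prove that the scheme-theoretic fiber of $Y^n\to Y^n/\mathfrak S_n$ over the origin has length $n^n$, and we identify it as a representation of $\mathfrak S_n$. This gives the character of the local Weyl module of highest weight $n\omega_1$ at any du Val point.

## 1. Introduction

Let $\Gamma\subset SL_2(\mathbb C)$ be a finite subgroup, $A=\mathbb C[x,y]^\Gamma$ and $Y=\operatorname{Spec}A$. Write $Z_+$ for the augmentation ideal of $Z=(A^{\otimes n})^{\mathfrak S_n}$. The algebra of functions on the zero fiber of $Y^n\to Y^n/\mathfrak S_n$ is
$$C_n=A^{\otimes n}/Z_+A^{\otimes n}.$$
For trivial $\Gamma$, Haiman [H2] used the Procesi bundle to prove that $\dim C_n=(n+1)^{n-1}$. Our main result, Theorem 5.1, treats all the other finite subgroups of $SL_2$. The answer does not depend on the subgroup:
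$$C_n\simeq(\mathbb C^n)^{\otimes n}\otimes\operatorname{sgn},\qquad \dim C_n=n^n,$$
where $\mathfrak S_n$ permutes the tensor factors.

Feigin and Loktev [FL1] introduced such algebras for arbitrary varieties in order to describe local Weyl modules, and raised the problem of singular points. Kuwabara [Ku] solved it for a node of a curve.

The algebra $C_n$ is also the $\Gamma^n$-invariant part of the diagonal coinvariant ring of $\Gamma_n=\Gamma^n\rtimes\mathfrak S_n$. Noncommutative deformations give lower bounds for this ring [Go, GHL, CG]. For the whole ring these bounds are not sharp, already in type $B_4$ [H1, AG]. We show that the lower bound is attained on $\Gamma^n$-invariants. We do not determine the whole ring, nor the grading on $C_n$.

The new part of the theorem is thus the upper bound. Its proof does not involve the $n!$ theorem. In characteristic $p$, we realize the local Weyl module for $\mathfrak{gl}_p\otimes A$ as the translate of a one-dimensional module over a quantized Hilbert scheme. Its dimension is then bounded by the number of generators of the sections of a line bundle. We find the growth of this number from a Calogero–Moser deformation, and let $p\to\infty$.

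The use of splitting bundles in characteristic $p$ comes from [BK, BFG]. The closest earlier work is that of Boixeda Alvarez and Losev [BAL], who tensor a Procesi bimodule of a Weyl group with the trivial module and compute the dimension of the result. The comparison of Hilbert schemes with Calogero–Moser spaces in a flat family is as in Bellamy and Ginzburg [BG].

Section 2 contains three general lemmas. In section 3 we prove the lower bound and deform a Hilbert–Chow fiber to $\mathbb P^n$. Section 4 is in characteristic $p$, and the theorem is deduced in section 5.

## 2. Kleinian singularities

From now on $\Gamma\ne1$. Let $\mathfrak m\subset A$ be the ideal of the origin. Put $Y_n=\operatorname{Spec}Z$, and let $Y_n^\circ$ be its smooth locus, which consists of the sets of $n$ distinct nonzero points of $Y$.

For an algebra or module $B$, write $\operatorname{Sym}^nB=(B^{\otimes n})^{\mathfrak S_n}$. If $B$ is an algebra and $n!$ is invertible, then $\operatorname{Sym}^nB$ is generated by the power sums
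$$\sigma(b)=\sum_j b^{(j)},\qquad b^{(j)}=1\otimes\dots\otimes b\otimes\dots\otimes1.$$
In particular, the ideal $Z_+$ is generated by $\sigma(\mathfrak m)$.

Let $\mathcal G$ be a vector bundle on a scheme that is projective over a complete local ring with algebraically closed residue field. By Krull–Schmidt, the simple $\operatorname{End}\mathcal G$-modules correspond to the indecomposable summands of $\mathcal G$. The dimension of a simple module is the multiplicity of the corresponding summand. We call $\mathcal G$ *rigid* if $H^1(\mathcal End\,\mathcal G)=0$.

**Lemma 2.1.** *Let $S$ be the minimal resolution of a complete Kleinian singularity over an algebraically closed field. A rigid bundle on $S$ is determined by its rank and its degrees on the exceptional curves.*

*Proof.* Take two such bundles, of rank $r$. They have the same determinant $\mathcal D$, since the singularity is rational. After a common twist, both are globally generated. Then $r-1$ general sections are independent along the one-dimensional closed fiber, hence everywhere. So both bundles occur in the family $\mathcal G_u$ of extensions parametrized by the finite dimensional vector space $\operatorname{Ext}^1(\mathcal D,\mathcal O^{r-1})$.

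If $\mathcal G_{u_0}$ is rigid, then by cohomology and base change its identity map extends to maps $\mathcal G_{u_0}\to\mathcal G_u$ for $u$ near $u_0$. These are isomorphisms for $u$ in a nonempty open set. Any two such open sets meet. $\square$

In type $A_1$, it follows that the rigid bundles are the sums $\mathcal O(a)^{\oplus r}\oplus\mathcal O(a+1)^{\oplus s}$.

For an $A$-module $M$, put $M_j=A^{\otimes(j-1)}\otimes M\otimes A^{\otimes(n-j)}$. We regard its elements as functions of $y_1,\dots,y_n\in Y$. The restrictions of $M_j$ and $M_l$ to the diagonal $y_j=y_l$ are both $M\otimes A^{\otimes(n-2)}$.

**Lemma 2.2.** *Let $\phi_j\in M_j$, $1\le j\le n$, and assume that $\phi_j=\phi_l$ on $y_j=y_l$ for all $j,l$. Then there is $\Phi(y_1,\dots,y_n;y_0)\in A^{\otimes n}\otimes M$ whose restriction to $y_0=y_j$ is $\phi_j$ for every $j$. The same holds for completed tensor products.*

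*Proof.* Let $P_j$ be the operator on $A^{\otimes n}\otimes M$ that substitutes $y_0$ for $y_j$. The $P_j$ are commuting idempotents. Identify $M_j$ with the image of $P_j$, so that the assumption reads $P_j\phi_l=P_l\phi_j$. Put
$$\Phi=\sum_l(1-P_1)\cdots(1-P_{l-1})\phi_l.$$
The operator $P_j$ kills the terms with $l>j$. Hence
$$P_j\Phi=\sum_{l\le j}(1-P_1)\cdots(1-P_{l-1})P_l\phi_j=\Big(1-\prod_{l\le j}(1-P_l)\Big)\phi_j=\phi_j.\qquad\square$$

**Lemma 2.3.** *Over an algebraically closed field of characteristic $p>|\Gamma_n|$, a filtered automorphism $h$ of $Z$ with $\operatorname{gr}h=\mathrm{id}$ is the identity.*

*Proof.* The preimage of $Y_n^\circ$ in $\mathbb A^{2n}$ has complement of codimension two. By purity, it has no nontrivial Galois cover of degree prime to $p$. So $h$ lifts to an automorphism $\tilde h$ of the polynomial ring, normalizing $\Gamma_n$.

A linear function satisfies a monic equation whose $i$th coefficient lies in $Z$ and has degree $i$. Its image under $\tilde h$ satisfies a monic equation whose $i$th coefficient has degree at most $i$, so this image has degree at most one. Thus $\tilde h$ is affine. It preserves the origin, which is the only $\Gamma_n$-fixed point. Therefore $h$ is graded, and $h=\operatorname{gr}h$. $\square$

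## 3. Calogero–Moser spaces

Let $\rho_i$, $i\in I$, be the irreducible representations of $\Gamma$, with $\rho_0$ trivial. Let $\alpha_i$ be the simple roots of the McKay quiver, and put $\delta=(\dim\rho_i)$.

For $\zeta\in\mathbb C^I$, let $\Pi^\zeta$ be the deformed preprojective algebra, and let $z\in\mathbb C\Gamma$ be the central element with trace $\zeta_i$ on $\rho_i$. A $\Pi^\zeta$-module is the same as a $\Gamma$-module with an equivariant pair of operators satisfying $[x,y]=z$. The algebra $\mathsf O^\zeta=e_0\Pi^\zeta e_0$ is filtered, with associated graded $A$ [CBH].

The vector $\beta_m=m\delta+\alpha_0$ is a positive real root. Call $\zeta$ *adapted to* $\beta_m$ if $\zeta\cdot\delta=1$, $\zeta\cdot\beta_m=0$, and $\zeta\cdot u\neq0$ for all integer vectors $0<u<\beta_m$. Such $\zeta$ exist because $\beta_m$ is indivisible and not proportional to $\delta$.

For adapted $\zeta$, every $\Pi^\zeta$-module of dimension $\beta_m$ is simple, as one sees by taking traces. By [CB, Theorem 1.2], the scheme of these modules is nonempty, reduced and irreducible, of dimension $\beta_m\cdot\beta_m-1$. Hence it is a single reduced orbit.

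### 3.1. The lower bound

The following argument is the deformation method of [FL2, Go], applied to modules considered in [EM].

**Proposition 3.1.** *The $\mathfrak S_n$-module $(\mathbb C^n)^{\otimes n}\otimes\operatorname{sgn}$ is a quotient of $C_n$.*

*Proof.* Take $\zeta$ adapted to $\beta_{n-1}$. The component at vertex $0$ of the simple module is a simple $\mathsf O^\zeta$-module $L$ of dimension $n$. By Burnside's theorem, $L^{\otimes n}$ is generated over $(\mathsf O^\zeta)^{\otimes n}$ by a nonzero vector $\omega\in\Lambda^nL$. Filter $L^{\otimes n}$ by applying the filtration of the algebra to $\omega$. Since $\sigma(b)\omega=\operatorname{tr}_L(b)\,\omega$, the cyclic $A^{\otimes n}$-module $\operatorname{gr}L^{\otimes n}$ is killed by $Z_+$. Its generator transforms by $\operatorname{sgn}$. $\square$

### 3.2. The zero fiber

Let $X_n$, resp. $X'_n$, be the scheme of $\Gamma$-stable ideals $J\subset\mathbb C[x,y]$ whose quotient is isomorphic to $\mathbb C\Gamma^{\oplus n}$, resp. $\mathbb C\Gamma^{\oplus n}\oplus\rho_0$. These are the quiver varieties of dimension vectors $n\delta$ and $\beta_n$, with one-dimensional framing at $0$. They are smooth, connected and symplectic, of dimension $2n$ [Na, CB].

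The support of $J$ is a sum of $n$ orbits, with one extra copy of the origin in the case of $X_n'$. This gives projective morphisms to $Y_n$ which are isomorphisms over $Y_n^\circ$. They are symplectic resolutions, hence semismall [Ka]. The variety $X_1$ is the minimal resolution of $Y$.

Let $\mathcal V_i$ be the tautological bundles, with fibers $\operatorname{Hom}_\Gamma(\rho_i,\mathbb C[x,y]/J)$. On either variety, let $\mathcal V$ be the bundle with fiber $(\mathbb C^2\otimes\mathbb C[x,y]/J)^\Gamma$, and put
$$\mathcal L=\det\mathcal V,\qquad M=(\mathbb C^2\otimes\mathbb C[x,y])^\Gamma.$$
Since $(\mathbb C^2)^\Gamma=0$, the bundle $\mathcal V$ has rank $2n$ in both cases. It is globally generated by $M$.

**Theorem 3.2.** *Let $F\subset X_n'$ be the scheme-theoretic fiber over $0\in Y_n$. The pair $(F,\mathcal L)$ is a flat projective degeneration of $(\mathbb P^n,\mathcal O(2n))$. In particular,*
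$$\chi(F,\mathcal L^k)=\binom{2nk+n}{n}.$$

*Proof.* Take $\zeta$ adapted to $\beta_n$, and put $V=\mathbb C\Gamma^{\oplus n}\oplus\rho_0$. Consider the family $\mathfrak X\to\mathbb A^1$ of quiver varieties defined by
$$[x,y]+ij=tz,\qquad i\in V^\Gamma,\quad j\in(V^\Gamma)^*,$$
where $i$ is a cyclic vector. This family is smooth. Its fiber at $t=0$ is $X_n'$, and the other fibers are resolutions of Calogero–Moser spaces.

Taking the trace gives $j(i)=t\,\zeta\cdot\beta_n=0$. So $j$ is a section of the rank $n$ bundle $(\mathcal V_0/\mathcal O i)^*$. It vanishes on the fiber $t=0$ [Na, Chapter 2]. Hence $s=j/t$ is a regular section. Let $\mathfrak F$ be its zero scheme.

For $t\ne0$, the fiber $\mathfrak F_t$ is given by $j=0$. It parametrizes nonzero vectors $i$, up to scalars, in the $(n+1)$-dimensional component at $0$ of the unique simple module of dimension $\beta_n$. Thus $\mathfrak F_t\simeq\mathbb P^n$ as a scheme. On it each $\mathcal V_i$ is a sum of copies of $\mathcal O(1)$, so $\mathcal L$ restricts to $\mathcal O(2n)$.

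Next we find $\mathfrak F_0$. For $a\in\mathfrak m$, let $\tilde a(x,y)$ be the corresponding symmetrized noncommutative polynomial. We have $\operatorname{tr}\big((c_1x+c_2y)^m[x,y]\big)=0$ for all $c_1,c_2,m$. Therefore $\operatorname{tr}(\tilde a[x,y])=0$, which gives
$$s(\tilde a\,i)=\operatorname{tr}_V(\tilde az).$$
At $t=0$ the right hand side equals $(\zeta\cdot\delta)\sigma(a)=\sigma(a)$, as one checks over the dense open set $Y_n^\circ$. The sections $a\,i$, $a\in\mathfrak m$, generate $\mathcal V_0/\mathcal Oi$ on $X'_n$. So the ideal of $\mathfrak F_0$ is generated by $Z_+$, that is, $\mathfrak F_0=F$.

The variety $\mathfrak X$ is projective over the corresponding affine quotient, which is a cone. The image of $\mathfrak F$ in this cone is closed and conical, and it meets $t=0$ only at the vertex. By graded Nakayama it is finite over $\mathbb A^1$. Hence $\mathfrak F$ is projective over $\mathbb A^1$.

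Finally, $\dim F\le n$ by semismallness. So the $n$ local equations of $\mathfrak F$ form a regular sequence in each fiber of $\mathfrak X$, and $\mathfrak F$ is flat over $\mathbb A^1$. $\square$

Let $g(k)$ be the minimal number of generators of the graded $Z$-module $H^0(X_n,\mathcal L^k)$.

**Corollary 3.3.** *We have $g(k)=(2n)^nk^n/n!+O(k^{n-1})$.*

*Proof.* The two crepant resolutions $X_n$ and $X'_n$ are isomorphic in codimension one. Their bundles $\mathcal L$ agree over $Y_n^\circ$, and both are generated by $\Lambda^{2n}M$. So they agree in codimension one, and their powers have the same sections.

Put $\bar X=\operatorname{Proj}\bigoplus_kH^0(X_n',\mathcal L^k)$, a normal variety. The morphism $X_n'\to\bar X$ is projective and birational, and $\mathcal L$ is the pullback of $\mathcal O(1)$. For large $k$, the function $g(k)$ is the Hilbert polynomial of the scheme-theoretic zero fiber $\bar F\subset\bar X$.

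Since $\dim F=n$, the morphism is finite over the generic point of each $n$-dimensional component of $\bar F$. By Zariski's main theorem it is an isomorphism there. The other components of $F$ are contracted, so they have degree zero. Hence $\bar F$ and $F$ have the same degree, which is $(2n)^n$ by Theorem 3.2. $\square$

## 4. The Hilbert scheme in characteristic $p$

### 4.1. Quantization

For $\chi\in\mathbb Z^I$, put $\mathcal O(\chi)=\bigotimes_i(\det\mathcal V_i)^{\chi_i}$ on $X_n$. Then $\mathcal L=\mathcal O(\kappa)$, where $\kappa_i=[\mathbb C^2:\rho_i]$, and $\kappa\cdot\delta=2$. Let $\epsilon\in\mathbb Z^I$ be the coordinate vector at $0$.

Quantum Hamiltonian reduction gives quantizations $\mathcal D_\lambda$ of $X_n$, and $\mathcal D_{\lambda+\chi}$-$\mathcal D_\lambda$-bimodules $\mathcal D_{\lambda,\chi}$ that quantize $\mathcal O(\chi)$; see [BL]. The algebra $\mathcal A^n_\lambda=H^0(\mathcal D_\lambda)$ is a filtered quantization of $Z$. We use the symmetrized quantum comoment map, so that $\mathcal A^n_{-\lambda}\simeq(\mathcal A^n_\lambda)^{\rm op}$. We need two known facts.

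**(Q1)** *If $\zeta\cdot\delta=1$, then $\mathcal A^n_{\zeta-\epsilon/2}\simeq\operatorname{Sym}^n\mathsf O^\zeta$ as filtered quantizations of $Z$.*

This is the description of $\mathcal A^n_\lambda$ as a spherical symplectic reflection algebra, in the case where the parameter of the transpositions is zero. See [Ho] for $n=1$, and [EGGO], [L1, §6.2] in general. Using opposite algebras as well, we get filtered isomorphisms that induce the identity on $Z$:
$$\mathcal A^n_\lambda\simeq\operatorname{Sym}^n\mathcal A^1_\lambda\qquad\text{whenever }\lambda\cdot\delta=\pm\tfrac12.\tag{4.1}$$

**(Q2)** *Fix $\lambda\in\mathbb Q^I$. For $p\gg0$, the same construction over $\mathbb F=\overline{\mathbb F}_p$ gives an Azumaya algebra $\mathcal D_\lambda$ of rank $p^{2n}$ on the Frobenius twist $X_n^{(1)}$. It depends only on $\lambda$ modulo $p$, and its global sections are the reduction of $\mathcal A^n_\lambda$. For every $\chi$, the bimodule $\mathcal D_{\lambda,\chi}$ is central over $\mathcal O_{X_n^{(1)}}$. Its Rees module is a $\mathbb G_m$-equivariant vector bundle on $X_n^{(1)}\times\mathbb A^1$, with fibers $\mathcal D_{\lambda,\chi}$ at $1$ and $\operatorname{Fr}_*\mathcal O(\chi)$ at $0$.*

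See [BFG, §4], [L2, §3] and [BL]. By graded Nakayama, if $H^1(\mathcal O(\chi))=0$, then
$$H^1(\mathcal D_{\lambda,\chi})=0,\qquad\operatorname{gr}H^0(\mathcal D_{\lambda,\chi})=H^0(\mathcal O(\chi)).\tag{4.2}$$

From now on we put
$$\lambda=\frac{\kappa-\epsilon}2,\qquad\lambda'=-\frac\epsilon2,\qquad k=\frac{p-1}2.$$
Then (4.1) applies to both $\lambda$ and $\lambda'$, and $\lambda+k\kappa\equiv\lambda'$ modulo $p$. The varieties, and the isomorphisms in (Q1) and (4.1) for these fixed parameters, are defined over a finitely generated subring of $\mathbb C$. So they can be reduced modulo all large $p$.

Since $k$ depends on $p$, we also need a statement that is uniform in the power of $\mathcal L$. Over $\mathbb C$, Kawamata–Viehweg vanishing gives $H^{>0}(X_n,\mathcal L^m)=0$ for all $m\ge0$. As $\mathcal L$ is globally generated, each $\bigoplus_mH^i(\mathcal L^m)$ is a finite module over a finitely generated algebra. Apply generic freeness to these modules and to $\bigoplus_mH^0(\mathcal L^m)/Z_+H^0(\mathcal L^m)$. We find that, for $p\gg0$ and all $m\geq0$,
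$$H^1(X_{n,\mathbb F},\mathcal L^m)=0,\quad\text{and }H^0(X_{n,\mathbb F},\mathcal L^m)\text{ has }g(m)\text{ homogeneous generators.}\tag{4.3}$$

Finally, the reduction of (4.1) is linear over $Z^{(1)}=\operatorname{Sym}^nA^{(1)}$. Indeed, the two sides give two central embeddings of $Z^{(1)}$. The associated graded of each is the Frobenius isomorphism onto $Z^p$, which is the Poisson center of $Z$. So both embeddings are onto the center, and they agree by Lemma 2.3.

### 4.2. Splitting bundles

Until the end of section 4, we work over $\mathbb F$, pass to Frobenius twists, and change base to the completion of $Y_n^{(1)}$ at $0$. We keep the symbols $A,Z,M,X_n,\mathcal L$ for the resulting objects, and tensor powers are completed.

**Lemma 4.4.** *There are rigid bundles $\mathcal E_n,\mathcal E_n'$ of rank $p^n$ on $X_n$ such that*
$$\mathcal D_\lambda=\mathcal End\,\mathcal E_n,\qquad\mathcal D_{\lambda'}=\mathcal End\,\mathcal E'_n,\qquad\mathcal D_{\lambda,k\kappa}=\mathcal Hom(\mathcal E_n,\mathcal E_n').$$
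*On any complete curve in a geometric fiber of $X_n\to Y_n$, their slopes $\mu=\deg/\operatorname{rk}$ satisfy*
$$\mu(\mathcal E_n')-\mu(\mathcal E_n)=\frac kp\deg\mathcal L.\tag{4.5}$$

*Proof.* Let $n=1$. An Azumaya algebra splits on the reduced closed fiber, which is a curve over $\mathbb F$. The splitting lifts to all infinitesimal neighborhoods, since the obstructions lie in coherent $H^2$. It then algebraizes by Grothendieck's existence theorem.

For general $n$, the case $n=1$, the isomorphism (4.1) and Galois descent show that both algebras split at the generic point. The scheme $X_n$ is regular and integral, so its Brauer group embeds in that of its function field. Hence both algebras split. A bimodule of rank $p^{2n}$ is $\mathcal Hom(\mathcal E_n,\mathcal E'_n)$ up to a line bundle, which we absorb into $\mathcal E'_n$. Rigidity follows from (4.2) with $\chi=0$.

By (Q2), the bundles $\mathcal D_{\lambda,\chi}$ and $\operatorname{Fr}_*\mathcal O(\chi)$ have the same degree on a complete curve. For $\chi=0$ this degree is zero. In general, $\det\operatorname{Fr}_*\mathcal O(\chi)$ differs from $\det\operatorname{Fr}_*\mathcal O$ by the norm of $\mathcal O(\chi)$, which is $\mathcal O(p^{2n-1}\chi)$. Dividing by the rank $p^{2n}$ gives (4.5). $\square$

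We are free to twist $\mathcal E_n$ and $\mathcal E'_n$ by the same line bundle.

**Lemma 4.6.** *One can take $\mathcal E_1'=\mathcal O^{\oplus p}$ and $\mathcal E_1=\mathcal O\oplus(\mathcal V^*)^{\oplus k}$.*

*Proof.* By (Q1), $\operatorname{End}\mathcal E_1'$ is a completion of $(\mathsf O^\epsilon)^{\rm op}$. A finite dimensional $\mathsf O^\epsilon$-module $L$ is the component at $0$ of the finite dimensional $\Pi^\epsilon$-module $\Pi^\epsilon e_0\otimes_{\mathsf O^\epsilon}L$. Taking the trace of the preprojective relation shows that $p$ divides $\dim L$. So every indecomposable summand of $\mathcal E_1'$ has multiplicity divisible by $p$. As the rank is $p$, we may assume that $\mathcal E_1'=\mathcal O^{\oplus p}$.

By (4.5), $\mathcal E_1$ now has the same rank and degrees as $\mathcal O\oplus(\mathcal V^*)^{\oplus k}$. The latter bundle is rigid, because there are no higher Ext groups between tautological bundles on $X_1$ [KV]. Apply Lemma 2.1. $\square$

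Put $M'=H^0(X_1,\mathcal V^*)$ and $N=H^0(\mathcal E_1)=A\oplus(M')^{\oplus k}$. The module $M'$ is a submodule of finite colength in $\operatorname{Hom}_A(M,A)$. The module $M$ is reflexive, and it has no free summand because $(\mathbb C^2)^\Gamma=0$. Hence
$$\operatorname{Hom}_A(M',A)=M,\qquad\langle M,M'\rangle\subset\mathfrak m.\tag{4.7}$$

The summand $\mathcal O$ has multiplicity one in $\mathcal E_1$, and every other indecomposable summand has multiplicity at least $k>1$. Let $e_1$ be the projector onto $\mathcal O$, and let $\theta:\operatorname{End}\mathcal E_1\to\mathbb F$ be the corresponding character. Let $e_1'\in\operatorname{Mat}_p(A)$ be a diagonal matrix unit. By (4.1),
$$\mathcal A:=\operatorname{End}\mathcal E_n=\operatorname{Sym}^n(\operatorname{End}\mathcal E_1),\qquad\mathcal A':=\operatorname{End}\mathcal E'_n=\operatorname{Sym}^n\operatorname{Mat}_p(A).$$
The idempotents $e=e_1^{\otimes n}$ and $e'=(e_1')^{\otimes n}$ have rank one at the generic point, so their images are line bundles. Normalize the twist so that $e\mathcal E_n=\mathcal O$, and put $\mathcal N=e'\mathcal E'_n$.

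Assume that $n\ge2$. The singular locus of $Y_n$ has two components, both of codimension two. On $\Sigma_1$ one point lies at the origin, and on $\Sigma_2$ two points coincide. We pass to the complete transversal slices at their geometric generic points. This base change is flat, so it commutes with cohomology. Write $K$ for the algebraically closed residue field.

On the slice to $\Sigma_1$, the resolution becomes $X_1$ over $K$, and $\mathcal L$ becomes the bundle $\mathcal L$ of $X_1$.

The slice to $\Sigma_2$ is $\operatorname{Spec}K[[u,v]]^{\pm1}$, and the resolution becomes its minimal resolution. Here $\mathcal V$ is the sum of a trivial bundle and two copies of the tautological bundle $\mathcal O\oplus\mathcal O(1)$ of the Hilbert scheme of two points. So $\deg\mathcal L=2$.

Let $U$, resp. $U'$, be the fiber of $N^{\otimes n}$, resp. $(A^p)^{\otimes n}$, at the geometric generic point of $y_1=y_2$. The transposition $(12)$ gives decompositions $U=U_+\oplus U_-$ and $U'=U'_+\oplus U'_-$. In both cases the antisymmetric part has dimension $p^n\cdot k/p$.

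**Proposition 4.8.** (i) *Over the slice to $\Sigma_2$,*
$$\mathcal E_n\simeq(U_+\otimes\mathcal O)\oplus(U_-\otimes\mathcal O(-1)),\qquad\mathcal E'_n\simeq(U'_+\otimes\mathcal O)\oplus(U'_-\otimes\mathcal O(1)).$$

(ii) *The line bundle $\mathcal N$ is trivial on $X_n$.*

*Proof.* (i) On the slice, $\mathcal A$ becomes $(\operatorname{End}U\otimes K[[u,v]])^{\pm1}$. Its simple modules are $U_+$ and $U_-$, and $e$ is nonzero on $U_+$. The same holds for $\mathcal A'$ and $e'$. By Lemma 2.1,
$$\mathcal E_n\simeq(U_+\otimes\mathcal O)\oplus(U_-\otimes\mathcal O(\iota)),\qquad\mathcal E'_n\simeq(U'_+\otimes\mathcal O(a))\oplus(U'_-\otimes\mathcal O(a+\iota')),$$
where $\iota,\iota'\in\{\pm1\}$ and $a=\deg\mathcal N$. Equation (4.5) reads $pa=k(2+\iota-\iota')$. The last factor is $0$, $2$ or $4$, and $p$ is prime to $4k$. Hence $a=0$, $\iota=-1$ and $\iota'=1$.

(ii) Consider the slice to $\Sigma_1$, and put $q=p^{n-1}$. There $\mathcal A'$ becomes a matrix algebra, so $\mathcal E_n'\simeq\mathcal N^{\oplus pq}$. By (4.5) and Lemma 2.1, $\mathcal E_n\simeq(\mathcal E_1\otimes\mathcal N)^{\oplus q}$. The only summand of multiplicity $q$ in this bundle is $\mathcal N$.

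On the other hand, $\mathcal A$ becomes $\operatorname{End}\mathcal E_1\otimes\operatorname{Mat}_q(K)$, and $e$ is nonzero on its $q$-dimensional simple module $\theta\otimes K^q$. So the summand $e\mathcal E_n=\mathcal O$ has multiplicity $q$. Thus $\mathcal N$ is trivial over this slice, as it is over the slice to $\Sigma_2$ by (i).

It follows that $\mathcal N$ descends to a line bundle on an open set $\Omega\subset Y_n$ that contains $Y_n^\circ$ and the generic points of $\Sigma_1$ and $\Sigma_2$. Pull this line bundle back to the preimage of $\Omega$ in the spectrum of the power series ring in $2n$ variables. That ring is factorial, so the pullback is trivial. We may choose a generator on which $\Gamma_n$ acts by a character. This character is trivial on the inertia groups over $\Sigma_1$ and $\Sigma_2$, and these groups generate $\Gamma_n$. Hence the generator is invariant, and $\mathcal N$ is trivial over $\Omega$.

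By semismallness, every exceptional divisor dominates $\Sigma_1$ or $\Sigma_2$. So the complement of the preimage of $\Omega$ has codimension at least two in $X_n$, and $\mathcal N$ is trivial. $\square$

### 4.3. Translating the one-dimensional module

Let $\mathbb F_\theta$ be the one-dimensional $\mathcal A$-module given by $\theta^{\otimes n}$, and put $\mathcal B=\operatorname{Hom}(\mathcal E_n,\mathcal E'_n)$.

**Theorem 4.9.** *There is an isomorphism*
$$\mathcal B\otimes_{\mathcal A}\mathbb F_\theta\simeq\operatorname{Sym}^n(A^p)/Z_+\operatorname{Sym}^n(A^p).$$

*Proof.* By Proposition 4.8(ii),
$$H^0(\mathcal E_n)=\mathcal Ae=\operatorname{Sym}^nN,\qquad\mathcal Be=H^0(\mathcal E_n')\simeq\mathcal A'e'=\operatorname{Sym}^n(A^p).$$
An element $\phi\in\mathcal B$ gives a $Z$-linear map between these modules. This map extends uniquely to an equivariant $A^{\otimes n}$-linear map
$$\phi:N^{\otimes n}\to(A^p)^{\otimes n}.$$
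Indeed, it extends over $Y_n^\circ$ by Galois descent, and then across codimension two because the target is free over a normal ring.

*Step 1. The fiber of $\phi$ at the generic point of $y_1=y_2$ kills $U_-$.*

On the slice, $\phi$ is an invariant element of $\operatorname{Hom}(U,U')\otimes K[[u,v]]$. Its block $U_-\to U'_+$ consists of odd series, so it vanishes at $u=v=0$.

By Proposition 4.8(i), each entry of the block $U_-\to U'_-$ is the map on global sections induced by a morphism $\mathcal O(-1)\to\mathcal O(1)$. If this entry were a unit, the morphism would be surjective, since $\mathcal O(1)$ is globally generated. It would then be an isomorphism, which is impossible. So this block vanishes at $u=v=0$ too.

By symmetry, the same statement holds on every diagonal $y_j=y_l$.

*Step 2. The relations.*

The kernel $\mathfrak n$ of $\mathcal A\to\mathbb F_\theta$ is generated as a left ideal by the elements $\sigma(b)$, $b\in\ker\theta$. Since $1-e\in\mathfrak n$, we have
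$$\mathcal B\otimes_{\mathcal A}\mathbb F_\theta=\mathcal Be/\mathcal B\mathfrak ne.$$
The submodule $\mathcal B\mathfrak ne$ is spanned by the vectors
$$\phi\Big(\sum_jw^{(j)}\Big),\qquad\phi\in\mathcal B,\quad w\in\mathfrak m\oplus(M')^{\oplus k}\subset N.\tag{4.10}$$
The vectors with $w\in\mathfrak m$ span $Z_+\operatorname{Sym}^n(A^p)$. It remains to show that the others give nothing more.

*Step 3. Interpolation.*

Fix one copy of $M'$ in $N$ and one coordinate of the free $A^{\otimes n}$-module $(A^p)^{\otimes n}$. Restrict that coordinate of $\phi$ to $A^{\otimes(j-1)}\otimes M'\otimes A^{\otimes(n-j)}$. By (4.7), this gives an element $\phi_j\in M_j$.

For $w\in M'$, the vector $w^{(j)}-w^{(l)}$ is antisymmetric on $y_j=y_l$. So Step 1 shows that $\phi_j=\phi_l$ at the generic point of this diagonal. They agree on the whole diagonal, since $M\otimes A^{\otimes(n-2)}$ is torsion free.

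Lemma 2.2 now gives a convergent sum $\Phi=\sum_\nu a_\nu\otimes m_\nu$, with $a_\nu\in A^{\otimes n}$ and $m_\nu\in M$, which interpolates the $\phi_j$. The chosen coordinate of (4.10) is therefore
$$\sum_j\langle\phi_j,w^{(j)}\rangle=\sum_\nu a_\nu\,\sigma(\langle m_\nu,w\rangle).$$
By (4.7), this lies in the closed ideal $Z_+A^{\otimes n}$. Averaging over $\mathfrak S_n$, we conclude that (4.10) lies in $Z_+\operatorname{Sym}^n(A^p)$. $\square$

## 5. The coinvariant algebra

We return to the notation of the introduction.

**Theorem 5.1.** *For every nontrivial finite subgroup $\Gamma\subset SL_2(\mathbb C)$ and every $n\geq1$, there is an isomorphism of $\mathfrak S_n$-modules*
$$C_n\simeq(\mathbb C^n)^{\otimes n}\otimes\operatorname{sgn}.$$

*Proof.* We may assume that $n\geq2$. By Proposition 3.1, it suffices to show that $\dim C_n\le n^n$.

Take $p\gg0$. Reduction modulo $p$, Frobenius twist and completion do not change the dimension of $C_n$. By Theorem 4.9,
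$$\mathcal B\otimes_{\mathcal A}\mathbb F_\theta\simeq\big((\mathbb F^p)^{\otimes n}\otimes C_{n,\mathbb F}\big)^{\mathfrak S_n}.$$
Each set of $n$ distinct basis vectors of $\mathbb F^p$ contributes a copy of $C_{n,\mathbb F}$ to the right hand side. So this space has dimension at least $\binom pn\dim C_n$.

On the other hand, $\mathcal B$ is the completion of $H^0(\mathcal D_{\lambda,k\kappa})$. By (4.2) and (4.3), the associated graded of this filtered bimodule has $g(k)$ homogeneous generators over $Z$. Their lifts generate $\mathcal B$ as a right $\mathcal A$-module. Since $\mathbb F_\theta$ is one-dimensional, Corollary 3.3 gives
$$\binom pn\dim C_n\le g\Big(\frac{p-1}2\Big)=\frac{n^np^n}{n!}+O(p^{n-1}).$$
Letting $p\to\infty$, we get $\dim C_n\le n^n$. $\square$

By [FL1], the local Weyl module of $\mathfrak{sl}_r\otimes A$ at the origin with highest weight $n\omega_1$ is $((\mathbb C^r)^{\otimes n}\otimes C_n)^{\mathfrak S_n}$. Hence we obtain:

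**Corollary 5.2.** (i) *As an $\mathfrak{sl}_r$-module, this local Weyl module is $\Lambda^n(\mathbb C^r\otimes\mathbb C^n)$. Its dimension is $\binom{rn}n$.*

(ii) *The $Z$-module $\Lambda^nA$ of alternating functions on $Y^n$ has exactly $\binom{2n-1}n$ minimal generators.*

**Corollary 5.3.** *The conclusion of Theorem 5.1 holds at every du Val point, normal crossing point $xy=0$, and pinch point $x^2+y^2z=0$ of a complex surface. It fails at every rational surface singularity that is not du Val.*

*Proof.* For any pointed variety and any $a\in\mathfrak m$, the elementary symmetric functions of the $a^{(j)}$ vanish in $C_n$. So $(a^{(j)})^n=0$, and by polarization $C_n$ depends only on $A/\mathfrak m^n$. Modulo $\mathfrak m^n$, the two non-isolated singularities agree with the du Val singularities $xy=z^m$ and $x^2+y^2z=z^m$, for large $m$.

For the last claim, note that $C_2\simeq A/\mathfrak m^2$. If $\dim C_2=4$, then the singularity is a hypersurface. A rational hypersurface singularity of dimension two is du Val. $\square$

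**Remark 5.4.** For $r=p=2k+1$, the dimension $\binom{pn}n$ in Corollary 5.2 is exactly the Euler characteristic $\chi(F,\mathcal L^k)$ of Theorem 3.2. The proof used only the leading terms of these two polynomials.

**Question 5.5.** What is the graded character of $C_n$ in types $D$ and $E$? Does the equality $\dim C_n=n^n$ for all $n$ characterize du Val points among all normal surface singularities?
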